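# Counting points on abelian varieties in time $(\log q)^{2g+2+\varepsilon}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic algorithm that counts the points of any elliptic curve over any finite field $\mathbb F_q$ in $O((\log q)^{4+\varepsilon})$ bit operations. This lowers the exponent 5 of Schoof's algorithm, with no unproved hypothesis. For abelian varieties of dimension $g$, and curves of genus $g$, we give a Las Vegas algorithm with exponent $2g+2+\varepsilon$. In genus 2 the exponent drops from 8 to 6, and in genus 3 from 14 to 8. On the way we compute the $\ell$-torsion of an abelian variety in time almost linear in its size. This rests on an algorithm that solves zero-dimensional projective systems in a fixed number of variables in time almost linear in the Bézout bound.

## 1. Introduction

Lubicz and Robert [LR] showed how to compute an isogeny of abelian varieties from its kernel. They identified two remaining obstacles. The most expensive step is finding the $\ell$-torsion, which already costs $\tilde O(\ell^6)$ field operations for surfaces. And their method does not accelerate Schoof's point counting algorithm, as isogenies do in dimension one. We compute the torsion in almost optimal time and obtain such an acceleration in every dimension.

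### Results

Let $k=\mathbb F_q$ have characteristic $p$, and let it be given as $\mathbb F_p[\theta]$ modulo an irreducible polynomial. Time means bit operations on a random access machine. Fix $\varepsilon>0$. A Las Vegas algorithm always returns a correct answer, and its time is expected time.

**Theorem A.** *There is a deterministic algorithm that computes $\#E(k)$, for every elliptic curve $E/k$, in time $O((\log q)^{4+\varepsilon})$.*

As in Pila's work [P1], an abelian variety is given by projective equations, its origin, and addition formulas on an open cover of $A\times A$. We fix a *format*: bounds on the ambient dimension and on the number and degrees of these polynomials. Constants may depend on the format, but exponents do not.

**Theorem B.** *There is a Las Vegas algorithm that computes the characteristic polynomial of Frobenius of an abelian variety $A/k$ of dimension $g$ and fixed format in time $O((\log q)^{2g+2+\varepsilon})$. The same bound holds for the zeta function of a smooth projective curve of genus $g$ given by equations of fixed format.*

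The statement about curves follows from the first statement. The curves of a given format are parametrized by a scheme of finite type over $\mathbb Z$. On each piece of a finite stratification, their Jacobians are specializations of one presentation; see [P2, Theorem E].

A *univariate representation* of a finite set $Z\subset\mathbb P^n(\bar k)$ consists of a squarefree $\mu\in k[T]$ and elements $v_0,\dots,v_n\in k[T]/(\mu)$ such that $t\mapsto(v_0(t):\dots:v_n(t))$ is a bijection from the roots of $\mu$ to $Z$. Below, $C$ denotes a sufficiently large constant.

**Theorem C.** *Let $A$ be as in Theorem B, let $\ell$ be prime to $q$, and let $q\ge C\ell^{4g}$. A Las Vegas algorithm computes a univariate representation of $A[\ell]$ in time $O((\ell^{2g}\log q)^{1+\varepsilon})$.*

**Theorem D.** *Fix $n,s\ge1$. Let $f_1,\dots,f_s\in k[x_0,\dots,x_n]$ be forms of positive degrees at most $D$, with zero set $Z\subset\mathbb P^n(\bar k)$, and let $q\ge CD^{2n}$. Las Vegas algorithms do the following in time $O((D^n\log q)^{1+\varepsilon})$.*

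1. *Decide whether $Z$ is empty. If it is, find $N=O(D)$ and forms $b_{ij}$ with $x_j^N=\sum_i b_{ij}f_i$ for every $j$.*
2. *If $Z$ is finite, compute a univariate representation of $Z$.*

For smaller $q$, Theorems C and D apply over an extension of logarithmic degree, with the same time bounds. Both are optimal up to $\varepsilon$, by the size of the output. Theorem D assumes no genericity and no reducedness.

### Previous results

The table gives the best exponents of $\log q$ known to me that hold in large characteristic, ignoring $\varepsilon$. In small characteristic, $p$-adic methods are faster.

| Input | Previous exponent | Here |
|---|---|---|
| Elliptic curves, proved worst case | $5$ (Schoof [S1], with fast arithmetic) | $4$, deterministic |
| Genus 2 | $8$ (Gaudry–Schost [GS2]) | $6$ |
| Genus 3 | $14$, hyperelliptic case (Abelard–Gaudry–Spaenlehauer [AGS2]) | $8$ |
| Hyperelliptic, genus $g$ | $cg$ for an unspecified constant $c$ [AGS1] | $2g+2$ |
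| Abelian varieties | depends on the format (Pila [P1], Adleman–Huang [AH]) | $2g+2$ |

The randomized Schoof–Elkies–Atkin algorithm [S2] has heuristic exponent 4. Shparlinski and Sutherland [SS] prove this on average under GRH, and note that for an individual curve even GRH gives only 5.

Assuming enough Elkies primes, Kieffer [Ki] obtains exponent 7 for reductions of a fixed abelian surface over a number field, and 6 amortized over many reductions. He obtains 4 for surfaces with fixed real multiplication.

For polynomial systems over finite fields, the best general bound I know is nearly quadratic in the Bézout number, for generic square systems [HL1]. Almost linear elimination was known in two variables [HL2, Vi].

Our results are asymptotic. The constants grow quickly with $g$, and no practical speedup is claimed.

### Method and credits

Theorem D is an induction on dimension. A Nullstellensatz certificate at infinity places the solutions in a complete intersection of length $O(D^n)$ with fast arithmetic. Inversion in that algebra produces the next certificate. Passing to such complete intersections is classical in residue theory [CDS]. The arithmetic uses relaxed division [H] and the method of Kedlaya and Umans [KU], which was adapted to other quotient algebras in [PS, HL2, Vi].

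For point counting, the costly operation is raising to the power $q$. Except at one prime, we do it only on sets of size $O(\ell^{2g-1})$, such as the set of lines in $A[\ell]$. Working with lines goes back to Atkin and Elkies (see [S2]), to [CCR], and in higher genus to [GS1]. What is new is that we extract enough information for Chinese remaindering whether or not Frobenius fixes a line.

## 2. Fast arithmetic

Write $\Lambda(M)$ for a time bound $O((M\log q)^{1+\varepsilon})$ that is achievable for every fixed $\varepsilon>0$. It absorbs factors $M^{o(1)}$ and covers $\tilde O(M)$ operations in $k$. In this section $q\ge CM^2$.

We use standard fast polynomial arithmetic [GG]. We also use the transposition principle [BLS]: a linear straight-line program can be transposed at essentially the same cost. The main external tool is the following.

**Theorem 2.1** (Kedlaya–Umans [KU, Corollaries 4.5 and 7.2, Theorem 7.6]). *Fix $w$. Given $K$ points of $k^w$, consider the linear map that evaluates at these points a polynomial of degree less than $d$ in each variable. This map and its transpose can be applied deterministically in time $\Lambda(d^w+K)$. Univariate modular composition in degree $M$ takes time $\Lambda(M)$. These statements hold over every finite field.*

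(For the transpose, one reduces to $K=d^w$ by padding.)

### Monic algebras

Fix $n$. A *monic algebra* is
$$R=k[x_1,\dots,x_n]/(G_1,\dots,G_n),\qquad G_i=x_i^N-g_i,\quad \deg g_i<N,$$
where $\deg$ is total degree. The leading monomials $x_i^N$ are pairwise coprime, so the $G_i$ form a Gröbner basis. Thus $\dim R=N^n$. Elements of $R$ are represented uniquely by *reduced* polynomials, those of degree less than $N$ in each variable.

**Lemma 2.2** (cf. [H]). *Let $K\ge N$ and $\deg h\le K$. With $\tilde O(K^n)$ operations one can write $h=r+\sum Q_iG_i$, with $r$ reduced and $\deg Q_i\le K-N$. For fixed $G_i$, the algorithm is a linear straight-line program in $h$.*

*Proof.* Assign each non-reduced monomial to the first $x_i^N$ dividing it. This defines linear maps $\rho_i$ with $u=\rho_0(u)+\sum x_i^N\rho_i(u)$ and $\rho_0(u)$ reduced. It suffices to solve
$$u=h+\sum_i g_i\rho_i(u),\qquad \deg u\le K,$$
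for then $h=\rho_0(u)+\sum G_i\rho_i(u)$. The component of degree $j$ on the right depends only on components of $u$ of degree greater than $j$. So there is a unique solution, which we find by divide and conquer.

Let $I$ be an interval of degrees, and suppose that the contributions to $I$ from higher degrees have been accumulated. If $|I|=1$ we are done. Otherwise, solve the upper half of $I$, add its contribution to the lower half, and solve the lower half.

Only components of $g_i$ of degree at least $N-|I|$ enter the middle step. Use the variables $x_1,x_2/x_1,\dots,x_n/x_1$ and remove powers of $x_1$. That step then consists of $n$ products of polynomials of degree at most $|I|$ in the first variable and at most $K$ in the others. It costs $\tilde O(|I|K^{n-1})$ by Kronecker substitution. Summing over the recursion gives the bound. ∎

In particular, multiplication in $R$ costs $\tilde O(\dim R)$ operations.

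**Lemma 2.3.** *Fix $m$. Let $\dim R\le M$, let $a_1,\dots,a_m\in R$, and let $E_1\cdots E_m=O(M)$. In deterministic time $\Lambda(M)$ one can:*

1. *compute $f(a_1,\dots,a_m)$ for a given $f$ with $\deg_{Y_i}f<E_i$;*
2. *compute all $\lambda(a_1^{e_1}\cdots a_m^{e_m})$ with $0\le e_i<E_i$, for a given linear form $\lambda$ on $R$.*

*Proof.* Fix a small $\delta>0$ and put $d=\lceil M^\delta\rceil$. Writing exponents in base $d$ expresses $f$ as a polynomial $\tilde f$ in the monomials $Y_i^{d^j}$, of degree less than $d$ in each. The number of these variables is $w=\sum\lceil\log_dE_i\rceil$. It is bounded, and $d^w=O(Md^m)$.

Compute reduced representatives $b_1,\dots,b_w$ of the elements $a_i^{d^j}$. The polynomial $\tilde f(b_1(x),\dots,b_w(x))$ has degree less than $K=wdnN$. Evaluate the $b_j$ on a grid of $K^n=O(d^nM)$ points. Evaluate $\tilde f$ at the resulting points of $k^w$ by Theorem 2.1. Then interpolate, and reduce by Lemma 2.2. The cost is $\Lambda(M^{1+O(\delta)})$, and $\delta$ is arbitrary. This proves (1).

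Once the values of the $b_j$ are known, each step is linear in $f$ and can be transposed at the same cost. The transposed algorithm performs (2). ∎

### Finite sets

Let $Z$ be a Galois-stable set, identified with the roots of a squarefree $\mu\in k[T]$ of degree at most $M$. Then $k[Z]=k[T]/(\mu)$ is the algebra of Galois-equivariant functions $Z\to\bar k$. It is a monic algebra with $n=1$. We use the following deterministic operations.

* Stable subsets correspond to factors of $\mu$. Finding the zero set of a function, restricting a function, and gluing functions cost $\Lambda(M)$.
* If $\gamma:Z\to Z$ is equivariant and $T\circ\gamma$ is known, then $a\mapsto a\circ\gamma$ is a modular composition. By doubling, $\sum_{i<m}a\circ\gamma^i$ and $\prod_{i<m}a\circ\gamma^i$ take $O(\log m)$ compositions.
* Frobenius $\pi$ acts by $a\circ\pi=a^q$. Repeated squaring computes this in time $\Lambda(M\log q)$.

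**Remark 2.4** (Kaltofen–Shoup [KS]). If $p\le M$, then $q$-th powers in $k[Z]$ cost only $\Lambda(M)$. Indeed, the $p^i$-th power map is a ring endomorphism determined by the images of $\theta$ and $T$. Applying it takes $M$ modular compositions over $\mathbb F_p$ and one over $k$. So the $q$-th power map is obtained from the $p$-th by $O(\log\log q)$ such applications. In the same way, $p$-th roots of $M$ elements of $k$ cost $\Lambda(M)$. Hence squarefree parts in degree $M$ cost $\Lambda(M)$ in every characteristic.

### Minimal polynomials and idempotents

**Lemma 2.5.** *Let $R$ be a monic algebra with $\dim R\le M$, let $e\in R$ be a nonzero idempotent, and let $a\in eR$. In Las Vegas time $\Lambda(M)$ one can compute:*

1. *the minimal polynomial $\mu$ of $a$ in the algebra $eR$, together with a linear form $\lambda$ such that $\sum_{j\ge0}\lambda(ea^j)T^{-j-1}=u/\mu$ with $\gcd(u,\mu)=1$;*
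2. *an element $a^\sharp$ such that $aa^\sharp$ is the idempotent equal to $1$ exactly at the geometric points where $a\neq0$;*
3. *the semisimple part of $a$, that is, the element with squarefree minimal polynomial that differs from $a$ by a nilpotent.*

*Proof.* (1) For a uniformly random $\lambda$, the numerator $u$ is uniform among polynomials of degree less than $\deg\mu$. It is therefore coprime to $\mu$ with probability at least $1-M/q$. Compute $2M$ terms of the series by Lemma 2.3(2), and find its reduced denominator by Padé approximation. This denominator divides $\mu$. Accept it if it annihilates $a$, which we test by Lemma 2.3(1).

(2) Write $\mu=T^j\nu$ with $\nu(0)\ne0$. Choose $w$ with $T^{j+1}w\equiv1\pmod\nu$, and set $a^\sharp=a^jw(a)$.

(3) Let $\mu_0$ be the squarefree part of $\mu$. In $k[T]/(\mu)$, start from $S=T$ and iterate $S\leftarrow S-\mu_0(S)/\mu_0'(S)$. After $O(\log M)$ steps, $\mu_0(S)=0$ and $S-T$ is nilpotent. Return $S(a)$. ∎

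## 3. Polynomial systems: proof of Theorem D

### Part 1

We use induction on $n$, allowing zero forms. The exponent will be $N_n$, where $N_0=D$ and $N_n=nN_{n-1}+D$. For $n=0$, each form is a scalar multiple of a power of $x_0$, and the problem is trivial.

Let $n\ge1$ and $N=N_{n-1}$. Apply the induction hypothesis to the restrictions $f_i(0,x_1,\dots,x_n)$. If they have a common zero, then $Z\neq\emptyset$. Otherwise we obtain forms $b_{ij}$ of degree $N-\deg f_i$ with
$$x_j^N=\sum_i b_{ij}\,f_i(0,x_1,\dots,x_n)\qquad(1\le j\le n).$$
Put $\bar f_i=f_i(1,x_1,\dots,x_n)$ and
$$G_j=\sum_i b_{ij}\bar f_i .$$
Then $G_j$ is $x_j^N$ plus terms of lower degree. So $R=k[x_1,\dots,x_n]/(G_1,\dots,G_n)$ is a monic algebra of dimension $O(D^n)$, and its geometric points include $Z$.

Using Lemma 2.5(2), compute in $R$
$$e_i=\bar f_i\bar f_i^{\,\sharp},\qquad e=\prod_i(1-e_i),\qquad c_i=\bar f_i^{\,\sharp}\prod_{h<i}(1-e_h).$$
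The idempotent $e$ equals $1$ exactly on $Z$, and $1-e=\sum c_i\bar f_i$ by telescoping. Hence $Z=\emptyset$ if and only if $e=0$.

Suppose $e=0$. Regard the $c_i$ as reduced polynomials. Then $1-\sum c_i\bar f_i$ lies in $(G_1,\dots,G_n)$ and has degree at most $N_n$. Lemma 2.2 writes it as $\sum Q_jG_j$ with $\deg Q_j\le N_n-N$. Therefore
$$1=\sum_i\Big(c_i+\sum_jQ_jb_{ij}\Big)\bar f_i ,$$
and the coefficient of $\bar f_i$ has degree at most $N_n-\deg f_i$. Homogenizing gives the required identity for $x_0^{N_n}$.

Repeat with each other variable in the role of $x_0$. Since $n$ and $s$ are fixed, there are boundedly many steps and recursive calls, each of cost $\Lambda(D^n)$. ∎

### Part 2

We prove a more precise statement, which we use again in Section 4.

**Proposition 3.1.** *In the setting of Theorem D, one can decide in Las Vegas time $\Lambda(D^n)$ whether*

$(*)$ *$x_0$ does not vanish on $Z$, and $x_1/x_0$ is injective on $Z$.*

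*If $(*)$ holds, one also obtains a univariate representation with $v_0=1$ and $v_1=T$.*

*Proof.* The construction above either detects a zero with $x_0=0$, or produces $R$ and $e$. We may assume $e\ne0$. Since $k$ is perfect, the semisimple elements of $eR$ form a subalgebra that maps isomorphically onto $(eR)_{\rm red}$, the coordinate ring of $Z$. Let $y_i$ be the semisimple part of $ex_i$. Then $x_1$ is injective on $Z$ if and only if every $y_i$ is a polynomial $v_i(y_1)$ in $eR$.

We find the $v_i$ as in [Sh]. Apply Lemma 2.5(1) to $y_1$, obtaining $\mu,\lambda,u$. Lemma 2.3(2) gives the numerators $u_i$ in
$$\sum_{j\ge0}\lambda(y_iy_1^j)T^{-j-1}=u_i/\mu .$$
If $y_i=v_i(y_1)$, then $u_i\equiv v_iu\pmod\mu$. So set $v_i=u_i/u\bmod\mu$ and test whether $y_i=v_i(y_1)$. All tests succeed exactly when $(*)$ holds, and then $(\mu;1,v_1,\dots,v_n)$ represents $Z$. ∎

If $Z$ is finite, then $|Z|\le D^n$ by Bézout's inequality. The matrices that are singular, or that give coordinates violating $(*)$, lie on a hypersurface of degree $O(D^{2n})$. A random matrix over $k$ therefore succeeds with probability at least $1/2$. Repeating until success proves Part 2. ∎

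## 4. Torsion: proof of Theorem C

We reduce to a system of degree $O(\ell^2)$ in $\mathbb P^g$. To control degrees we use differential addition, as do the addition chains of [LR].

**Lemma 4.1.** *With a bounded number of field operations and $p$-th roots, one can compute an embedding $A\subset\mathbb P^r$ of bounded format, its ideal, and forms $B_{ij}$ of bidegree $(2,2)$ with the following property. For all $P,Q\in A(\bar k)$, the matrix $(B_{ij}(P,Q))$ is a nonzero multiple of $(X_i(P+Q)X_j(P-Q))$.*

*Proof.* Identify $A$ with the locus $P+Q=0$ in $A\times A$ and apply the Segre embedding. The hyperplane bundle becomes symmetric. Castelnuovo–Mumford regularity is bounded in terms of the format. So after a Veronese embedding of bounded degree, quadratic forms span $H^0(A,\mathcal L^2)$, where $\mathcal L=\mathcal O_A(1)$.

Let $\xi(P,Q)=(P+Q,P-Q)$. Since $\mathcal L$ is symmetric, $\xi^*(\mathcal L\boxtimes\mathcal L)\cong\mathcal L^2\boxtimes\mathcal L^2$ [Mu, §3]. By the Künneth formula, the sections $\xi^*(X_i\boxtimes X_j)$ are represented by forms $B_{ij}$ of bidegree $(2,2)$.

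These sections have no common zero. So any family of sections of $\mathcal L^2\boxtimes\mathcal L^2$ that is pointwise proportional to them is a constant multiple of them. In terms of the given addition formulas, proportionality is a linear condition on the coefficients of the $B_{ij}$, modulo the ideal of $A\times A$. Thus all the required objects come from Gröbner basis, radical and linear algebra computations of bounded size. ∎

**Coordinates.** Make a random linear change of coordinates. With probability at least $1/2$:

* (a) $X_0,\dots,X_g$ have no common zero on $A$, and $X_0$ is nonzero at the origin;
* (b) $X_0$ does not vanish on $A[\ell]$, and $X_1/X_0$ is injective on $A[\ell]$.

Indeed, the bad matrices lie on a hypersurface of degree $O(\ell^{4g})$. We test (a) directly, and will test (b) below. Write the origin as $(1:o_1:\dots:o_r)$.

**Multiplication by $\ell$.** Define tuples $F^{(m)}$ by $F^{(1)}=(X_0,\dots,X_r)$ and
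$$F_i^{(2m)}=B_{i0}(F^{(m)},F^{(m)}),\qquad F_i^{(2m+1)}=B_{i0}(F^{(m+1)},F^{(m)})/X_0\qquad(m\ge1).$$
We claim that $F^{(m)}$ consists of sections of $\mathcal L^{m^2}$ that have no common zero and define the map $[m]$.

The even step holds because $X_0$ is nonzero at the origin. In the odd step, the matrix $B_{ij}(F^{(m+1)},F^{(m)})$ is, at each point $P$, a nonzero multiple of $X_i((2m+1)P)X_j(P)$. So the quotient of its $(i,j)$ entry by $X_j$ is independent of $j$, and hence regular everywhere. Its degree is $2(m+1)^2+2m^2-1=(2m+1)^2$. This proves the claim.

On the chart $X_0=1$, the ladder on pairs $(F^{(m)},F^{(m+1)})$ evaluates $F^{(\ell)}$ with $O(\log\ell)$ ring operations and no division. The sections
$$f_i=F_i^{(\ell)}-o_iF_0^{(\ell)}\qquad(1\le i\le r)$$
cut out the reduced scheme $A[\ell]$.

**Projection.** By (a), the map $\mathrm{pr}=(X_0:\dots:X_g):A\to\mathbb P^g$ is finite, of bounded degree $d$. It is flat because both varieties are smooth. With an indeterminate $U$, write
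$$\operatorname{Norm}_{\mathrm{pr}}\Big(\sum_iU^{i-1}f_i\Big)=\sum_j\Phi_jU^j .$$
The $\Phi_j$ are boundedly many forms of degree $d\ell^2$ on $\mathbb P^g$. At a point $z$, the norm is the product of the polynomials $\sum_i U^{i-1}f_i(P)$ over the points $P$ above $z$, with multiplicities. It vanishes identically in $U$ exactly when one of these points lies in $A[\ell]$. So the zero set of the $\Phi_j$ is $\mathrm{pr}(A[\ell])$.

For $z\in k^g$ in the chart $X_0=1$, the algebra $\mathcal O_z$ of the fibre has dimension $d$ and is computed with $O(1)$ operations. Running the ladder in $\mathcal O_z$ and taking a determinant gives all $\Phi_j(1,z)$ with $O(\log\ell)$ operations. Interpolation on a grid of $(d\ell^2+1)^g$ points gives the $\Phi_j$ in time $\Lambda(\ell^{2g})$.

**Solving.** Apply Proposition 3.1 to the $\Phi_j$. Condition (b) holds if and only if it returns a representation with $\deg\mu=\ell^{2g}$. If (b) fails, start again.

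It remains to find $X_{g+1},\dots,X_r$. Let $z$ be the point of $\mathbb P^g$ corresponding to a root of $\mu$. Exactly one torsion point lies above $z$, and $A[\ell]$ is reduced. So $\mathcal O_z/(f_1,\dots,f_r)$ has dimension one, and the images of the $X_i$ in it are the coordinates of that point.

This computation uses $O(\log\ell)$ arithmetic operations and only $O(1)$ zero tests. Perform it over $k[T]/(\mu)$, splitting $\mu$ by a gcd at each test, and glue the results of the $O(1)$ branches. The cost is $\Lambda(\ell^{2g})$. ∎

By (b), $X_0(P-Q)\ne0$ for all $P,Q\in A[\ell]$. Hence $P+Q=(B_{00}(P,Q):\dots:B_{r0}(P,Q))$ on $A[\ell]$, without exceptions. So two equivariant maps $Z\to A[\ell]$, given by coordinates in $k[Z]$ normalized by $X_0=1$, can be added in time $\Lambda(|Z|)$.

## 5. Proof of Theorem B for $g\ge2$

The case $g=1$ follows from Theorem A after passing to a Weierstrass model. We may assume that $q$ is large.

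Let $\pi$ be the Frobenius endomorphism, $\chi$ its characteristic polynomial, and $\eta=\pi+q\pi^{-1}\in\operatorname{End}(A)$. We use the following standard facts.

* There is a monic $h\in\mathbb Z[Y]$ of degree $g$ with $\chi(T)=T^gh(T+q/T)$. Its roots have absolute value at most $2\sqrt q$.
* For a prime $\ell\ne p$, the characteristic polynomial of $\eta$ on $A[\ell]$ is $h^2\bmod\ell$.
* The algebra $\mathbb Q[\pi]$ is reduced. So the minimal polynomial $m\in\mathbb Z[Y]$ of $\eta$ is the squarefree part of $h$.

Let $\ell\neq p$ be an odd prime. A *line* is a subgroup of order $\ell$ in $A[\ell]$.

**Lemma 5.1.** *Every orbit of $\pi$ on lines has length at most $2^{g+1}\ell^g$.*

*Proof.* The ring $S=\mathbb F_\ell[\eta]\subset\operatorname{End}(A[\ell])$ has dimension at most $g$. Put $\Delta=\eta^2-4q$. The ring $S[W]/(W^2-\Delta)$ acts on $A[\ell]$ through $W\mapsto2\pi-\eta$. The element $(\eta+W)/2$ has norm $q$ and acts as $\pi$. So $\pi^2/q$ is the image of an element of the group
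$$\mathcal U=\{a+bW:\ a,b\in S,\ a^2-\Delta b^2=1\}.$$

Let $S'$ be a local factor of $S$, with residue field $F$. The equation $a^2-\Delta b^2=1$ has at most $2|F|$ solutions over $F$, and its gradient is nonzero at each of them. By Hensel's lemma, each has $|S'|/|F|$ lifts to $S'$. There are at most $g$ local factors, so $|\mathcal U|\le2^g\ell^g$. Finally, $\pi^{2|\mathcal U|}$ is a scalar. ∎

**Proposition 5.2.** *Let $g\ge2$ and $q\ge C\ell^{4g}$. The minimal polynomial $m_\ell$ of $\eta$ on $A[\ell]$ can be computed in Las Vegas time $\Lambda(\ell^{2g}+\ell^{2g-1}\log q)$.*

*Proof.* Let $V=A[\ell]\setminus\{0\}$. Theorem C gives $k[V]$, generated by the injective function $T=X_1/X_0$.

*Step 1: a function separating lines.* Choose $z\in k$ at random and put
$$s(P)=\prod_{c\in\mathbb F_\ell^\times}\big(z-T(cP)\big).$$
Since $\mathbb F_\ell^\times$ is cyclic, computing $s\in k[V]$ takes one scalar multiplication and $O(\log\ell)$ compositions.

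The value $s(P)$ depends only on the line through $P$. Distinct lines give distinct monic polynomials in $z$ of degree $\ell-1$. So $s$ separates lines for all but $O(\ell^{4g-1})$ values of $z$. Compute the minimal polynomial $\nu$ of $s$, and repeat until $\deg\nu=(\ell^{2g}-1)/(\ell-1)$. The cost is $\Lambda(\ell^{2g})$.

*Step 2: the orbits of lines.* Compute $Y^q\bmod\nu$ in time $\Lambda(\ell^{2g-1}\log q)$. The irreducible factors of $\nu$ correspond to the orbits of $\pi$ on lines. Their degrees divide $|\mathrm{GL}_{2g}(\mathbb F_\ell)|$, which has $\ell^{o(1)}$ divisors.

For each such divisor $d\le\deg\nu$, in increasing order, compute $Y^{q^d}\bmod\nu$ by $O(\log\ell)$ compositions, and remove the factors of degree $d$ by a gcd. Then apply the equal-degree factorization algorithm of von zur Gathen and Shoup [GSh]. In degree $M$, it uses an expected $(\log M)^{O(1)}$ modular compositions and $\tilde O(M\log q)$ further operations. So $\nu$ is completely factored in time $\Lambda(\ell^{2g-1}\log q)$.

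For an irreducible factor $\phi$ of $\nu$, call $\{P\in V:\phi(s(P))=0\}$ a *block*. A block consists of the points $c\pi^iP_0$, for one point $P_0$ and all $c\in\mathbb F_\ell^\times$ and $i$. By Lemma 5.1 it has $O(\ell^{g+1})$ points.

*Step 3: a small spanning set.* Take blocks until their union $X$ has at least $\ell^{2g-1}$ points. Since $g+1\le2g-1$, we have $|X|=O(\ell^{2g-1})$. A proper subspace of $A[\ell]$ has fewer than $\ell^{2g-1}$ nonzero points, so $X$ spans $A[\ell]$.

We obtain $k[X]$ by one composition and one gcd. Compute $T^q$ in $k[X]$, in time $\Lambda(\ell^{2g-1}\log q)$. By compositions and additions we then obtain the maps
$$P_j=\eta^j\pi^g=(\pi^2+q)^j\pi^{g-j}:\ X\to A[\ell]\qquad(0\le j\le g).$$
Since $\pi$ is invertible on $A[\ell]$, the operator $\sum c_j\eta^j$ kills a point of $X$ exactly when $\sum c_jP_j$ vanishes there.

*Step 4: the annihilator of a block.* All points of a block have the same annihilator in $\mathbb F_\ell[Y]$, where $Y$ acts as $\eta$. It is generated by a divisor of $m_\ell$, of degree at most $g$. To find it, restrict the $P_j$ to the block, and for $d=1,\dots,g$ search for a relation
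$$P_d+\sum_{j<d}c_jP_j=0 .$$

Write $c_j=c_j'+bc_j''$ with $b=\lceil\sqrt\ell\,\rceil$ and $0\le c'_j,c_j''<b$. The search becomes a collision search between two lists of $O(\ell^{g/2})$ maps, which we do by sorting. It costs $\Lambda(\ell^{g/2}\cdot\ell^{g+1})$. This is within $\Lambda(\ell^{2g})$ because $g\ge2$.

*Step 5: conclusion.* Start with $f=1$. Compute the subset of $X$ on which $f(\eta)$ is nonzero; it is a union of blocks. If it is nonempty, find one of these blocks by binary search through the factors of $\nu$, using $O(\log\ell)$ compositions and gcds. Replace $f$ by its least common multiple with the annihilator of that block, and repeat.

At all times $f$ divides $m_\ell$, and its degree increases in each round. So there are at most $g$ rounds. At the end, $f(\eta)$ kills the spanning set $X$, and therefore $f=m_\ell$. ∎

**Recovering $m$.** Apply Proposition 5.2 to all odd primes $\ell\ne p$ up to $C\log q$. The total time is $O((\log q)^{2g+2+\varepsilon})$.

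The polynomial $m_\ell$ divides $m\bmod\ell$, and both have the same roots as $h\bmod\ell$. Hence $m_\ell=m\bmod\ell$ whenever $\ell\nmid\operatorname{disc}m$. The coefficients of $m$ and its nonzero discriminant are bounded by $q^{O(1)}$. By Chebyshev's estimate, the primes used that do not divide $\operatorname{disc}m$ have product greater than twice the largest absolute value of a coefficient of $m$.

It follows that $\deg m=\max_\ell\deg m_\ell$, and that $m_\ell=m\bmod\ell$ for every $\ell$ attaining this maximum. Chinese remaindering over those primes gives $m$.

**Recovering $h$.** Factor $m=\prod\phi_i$ over $\mathbb Z$. As the degree is bounded, this takes time $O((\log q)^3)$ [LLL]. Then $h=\prod\phi_i^{e_i}$, and it remains to find the $e_i$.

Choose one of our primes $\ell_0$ that does not divide $\operatorname{disc}m$. For this prime only, compute Frobenius on all of $A[\ell_0]$ by repeated squaring. This takes time $\Lambda(\ell_0^{2g}\log q)$, which is within our bound. On $A[\ell_0]$ the operator $\eta$ is semisimple, and the $\phi_i$ are pairwise coprime modulo $\ell_0$. So
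$$\#\ker\big(\phi_i(\eta)\mid A[\ell_0]\big)=\ell_0^{\,2e_i\deg\phi_i}.$$
The left side is the degree of a gcd that we can compute. This determines the $e_i$, hence $h$ and $\chi$. ∎

## 6. Elliptic curves: proof of Theorem A

For $g=1$, a single block can be all of $E[\ell]\setminus\{0\}$, so the method of Section 5 gains nothing. Instead, we use isogenies to lift the action of Frobenius from lines to points. Everything in this section is deterministic.

Let $t$ be the trace of Frobenius, so that $\pi^2-t\pi+q=0$.

**Proposition 6.1.** *Let $\ell\ge5$ be a prime different from $p$, with $q\ge C\ell^4$. Then $t^2\bmod\ell$ can be computed in deterministic time $\Lambda(\ell^2+\ell\log q)$.*

*Deduction of Theorem A.* We may assume that $q$ is large. Use primes $\ell=O(\log q)$ whose product exceeds $4q$. Since $0\le t^2\le4q$, we obtain $t^2$ in time $O((\log q)^{4+\varepsilon})$.

If $t\ne0$, one of these primes, say $\ell_0$, does not divide $t$. A single step of Schoof's algorithm computes $t\bmod\ell_0$ with $\tilde O(\ell_0^2\log q+\ell_0^3)$ field operations, which is within our time bound. This determines the sign of $t$, and $\#E(k)=q+1-t$. ∎

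### Two lemmas

The division polynomial $\psi_\ell(x)$ is computed with $\tilde O(\ell^2)$ operations by the usual recurrences. A factor of $\psi_\ell$ describes a set $X\subset E[\ell]\setminus\{0\}$ stable under $\pi$ and negation. Put $Z=X/\{\pm1\}$. Then $k[Z]$ is $k[x]$ modulo that factor, and $k[X]=k[Z]\oplus k[Z]y$.

**Lemma 6.2.** *Let $\tau=c\pi$, where $c\in\mathbb F_\ell^\times$ need not be known, and suppose $\tau(X)=X$. Given $x\circ\tau$ and $y\circ\tau$ in $k[X]$, one can in time $\Lambda(\ell^2)$ either establish that every point of $X$ is an eigenvector of $\pi$, or compute $\operatorname{tr}\tau\in\mathbb F_\ell$.*

*Proof.* Compute $\tau^2$ by composition. We next compute the Weil pairings
$$\zeta(P)=e_\ell(P,\tau P),\qquad \xi(P)=e_\ell(P,\tau^2P).$$
These are even functions of $P$, so they lie in $k[Z]$.

For distinct nonzero $P,Q\in E[\ell]$, Miller's formula [Mi] is $e_\ell(P,Q)=(-1)^\ell f_P(Q)/f_Q(P)$. Here $f_P$ is the normalized function with divisor $\ell(P)-\ell(0)$. It is built in $O(\log\ell)$ steps from line functions whose zeros lie in $\langle P\rangle$, and the first of these vanishes at $P$. The sequence of steps is the same for all points of order $\ell$.

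Evaluate in $k[X]$ all the line functions that occur, and take their norms to $k[Z]$. Where a norm vanishes, $P$ and $Q$ are dependent and the pairing is $1$. Elsewhere all factors are invertible and the formula applies. Gluing gives $\zeta$ and $\xi$.

If $\zeta=1$, every point of $X$ is an eigenvector. Otherwise choose a coordinate form $\lambda$ on $k[Z]$ with $\lambda(\zeta)\ne\lambda(1)$. By Lemma 2.3(2), compute
$$a_i=\lambda(\zeta^i),\qquad b_i=\lambda(\xi\zeta^i)\qquad(i\in\mathbb Z/\ell).$$
The Cayley–Hamilton theorem gives $\xi=\zeta^{\operatorname{tr}\tau}$, so $b_i=a_{i+\operatorname{tr}\tau}$. The sequence $(a_i)$ is nonconstant and $\ell$ is prime, so the shift is unique. We find it with $O(\ell^2)$ comparisons. ∎

The next lemma uses standard trace formulas; compare [PS].

**Lemma 6.3.** *Let $p>\ell$. Suppose that $s\in k[Z]$ has known minimal polynomial $\nu$, and that all its fibres have $d=(\ell-1)/2$ elements. Given $v,w\in k[Z]$, one can compute in time $\Lambda(\ell^2)$ polynomials $H,W\in k[Y,U]$, of degree less than $\deg\nu$ in $Y$ and at most $d$ in $U$, such that for each root $c$ of $\nu$*
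$$H(c,U)=\prod_{s(z)=c}\big(U-v(z)\big),\qquad \frac{W(c,U)}{H(c,U)}=\sum_{s(z)=c}\frac{w(z)}{U-v(z)} .$$
*If $v$ is injective on each fibre of $s$, then $w=W(s,v)/\partial_UH(s,v)$.*

*Proof.* Let $t_j\in k[Y]/(\nu)$ be the function $c\mapsto\sum_{s(z)=c}w(z)v(z)^j$. The trace form of $k[Z]$ is given by Newton sums. So Lemma 2.3(2) yields all $\operatorname{Tr}(ws^iv^j)$ with $i<\deg\nu$ and $j\le d$. We recover each $t_j$ from the identity
$$\sum_{i\ge0}\operatorname{Tr}(ws^iv^j)\,Y^{-i-1}=\sum_c\frac{t_j(c)}{Y-c}=\frac{t_j\nu'\bmod\nu}{\nu}.$$

With $1$ in place of $w$, the $t_j$ are the power sums of the roots of $H$. Since $p>d$, one power series exponential over $k[Y]/(\nu)$ gives $H$. Then $W$ is the polynomial part of $H\sum_jt_jU^{-j-1}$. The last assertion follows by taking the residue at $U=v(z)$. ∎

### Proof of Proposition 6.1

Suppose first that $p\le\ell^2$. Take $X=E[\ell]\setminus\{0\}$ and $\tau=\pi$. The method of Remark 2.4, also keeping track of the image of $y$, computes $x^q$ and $y^q$ in time $\Lambda(\ell^2)$. Lemma 6.2 either gives $t\bmod\ell$, or shows that $\pi$ is scalar, in which case $t^2\equiv4q$.

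From now on $p>\ell^2$, and $E$ is $y^2=x^3+ax+b$. For a line $L$, let $h_L$ be the monic polynomial of degree $(\ell-1)/2$ whose roots are the abscissas of the nonzero points of $L$. Let $\sigma_L$ be the sum of these roots.

Vélu's formulas [Ve, BMSS] give an isogeny $\varphi_L$ with kernel $L$, preserving the differential $dx/y$, onto the curve $y^2=x^3+a_Lx+b_L$, where
$$a_L=a-5\sum_{Q\in L\setminus0}(3x_Q^2+a),\qquad b_L=b-7\sum_{Q\in L\setminus0}(5x_Q^3+3ax_Q+2b).$$
It is given by $\varphi_L(x,y)=(I_L(x),\,yI_L'(x))$, with
$$I_L=\ell x-2\sigma_L-2(3x^2+a)\frac{h_L'}{h_L}-4(x^3+ax+b)\Big(\frac{h_L'}{h_L}\Big)'.\tag{1}$$

The pair $(a_L,b_L)$ determines $L$. Indeed, if $L$ and $L'$ give the same pair, then $\varphi_L-\varphi_{L'}$ kills the invariant differential. Its degree is at most $4\ell<p$, so it is zero.

*Step 1: isolating at least three lines.* Compute the functions $\alpha(P)=a_{\langle P\rangle}$ and $\beta(P)=b_{\langle P\rangle}$ in $k[x]/(\psi_\ell)$. They are sums over the cyclic group $\mathbb F_\ell^\times$, so this takes $O(\log\ell)$ compositions.

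Apply Lemma 2.3(2) to the trace form and divide by $(\ell-1)/2$. This gives $\sum_La_L^ib_L^j$ for all $i,j\le\ell+1$. We therefore know the power sums $\sum_L(a_L+cb_L)^j$, for $j\le\ell+1$, as polynomials in $c$. Multipoint evaluation and fast conversion from power sums then give all the polynomials
$$\nu_c(Y)=\prod_L(Y-a_L-cb_L),\qquad c=0,1,\dots,3\ell,$$
with $\tilde O(\ell^2)$ operations in total.

Two distinct lines give the same root for at most one $c$. Fix any three of the $\ell+1$ lines. At most $3\ell$ values of $c$ make one of them collide with another line. Hence some $\nu_c$ has at least three simple roots, and we find such a $c$ by gcds.

Put $s=\alpha+c\beta$, and let $\nu$ be the factor of $\nu_c$ formed by its simple roots. Then $s$ identifies the roots of $\nu$ with a $\pi$-stable set $\Omega$ of at least three lines, and $s(\pi L)=s(L)^q$.

*Step 2: Frobenius on lines.* Compute
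$$\rho_1=Y^q\bmod\nu,\qquad\rho_2=Y^{q^2}\bmod\nu .$$
This takes time $\Lambda(\ell\log q)$. It is the only step that raises to the power $q$.

A linear automorphism of a plane that fixes three lines is scalar. So if $\rho_1=Y$, then $\pi$ is scalar on $E[\ell]$, and $t^2\equiv4q$. If $\rho_1\ne Y$ and $\rho_2=Y$, then $\pi^2=t\pi-q$ is scalar while $\pi$ is not, so $t\equiv0$.

In the remaining case $\pi^2$ is not scalar, so $t\not\equiv0$. Divide $\nu$ by $\gcd(\nu,\rho_2-Y)$ and shrink $\Omega$ accordingly. Now $\Omega$ is nonempty and $\pi$-stable, and the lines $L,\pi L,\pi^2L$ are distinct for each $L\in\Omega$.

Let $X$ be the set of nonzero points on the lines of $\Omega$. It is described by $\gcd(\psi_\ell,\nu(s))$. The fibres of $s$ on $Z=X/\{\pm1\}$ are the sets $(L\setminus0)/\{\pm1\}$.

*Step 3: evaluating isogenies.* Lemma 6.3 with $v=x$ gives a polynomial $H_0$ with $h_L(U)=H_0(s(L),U)$ for all $L\in\Omega$. Consequently
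$$h_{\pi^jL}(U)=H_0\big(\rho_j(s(L)),U\big)\qquad(j=1,2).$$
By formula (1) and Lemma 2.3(1), we can therefore compute in $k[Z]$ the functions
$$v_j(P)=I_{\pi^j\langle P\rangle}(x(P)),\qquad w_j(P)=I'_{\pi^j\langle P\rangle}(x(P))\qquad(j=1,2).$$
The denominators are invertible because $P\notin\pi^j\langle P\rangle$.

The isogeny $\varphi_{\pi L}$ is injective on $L$, so $v_1$ is injective on each fibre of $s$. Moreover $\varphi_{\pi\langle P\rangle}(P)$ has odd order $\ell$, so its ordinate is nonzero. Hence $w_1$ is invertible.

*Step 4: lifting to points.* Consider the automorphism $\tau=(t/q)\pi$ of $E[\ell]$. Although $t$ is unknown, we can compute $\tau$ on $X$. For $P\in X$ and $L=\langle P\rangle$, the relation $\pi^2=t\pi-q$ gives
$$\langle\tau P\rangle=\pi L,\qquad \tau P-P=q^{-1}\pi^2P\in\pi^2L .$$
Thus $\varphi_{\pi^2L}(\tau P)=\varphi_{\pi^2L}(P)$. Since $\pi\langle\tau P\rangle=\pi^2L$, these facts say that
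$$s\circ\tau=\rho_1(s),\qquad v_1\circ\tau=v_2,\qquad (yw_1)\circ\tau=yw_2.\tag{2}$$

Apply Lemma 6.3 with $v=v_1$ and $w=x$. It gives $H$ and $W$ with $x=W(s,v_1)/\partial_UH(s,v_1)$. Composing with $\tau$ and using (2), we obtain
$$x\circ\tau=\frac{W(\rho_1(s),v_2)}{\partial_UH(\rho_1(s),v_2)},\qquad y\circ\tau=\frac{y\,w_2}{w_1\circ\tau}.$$
Lemma 2.3(1) evaluates the first expression in time $\Lambda(\ell^2)$. One more composition gives $w_1\circ\tau$, and hence the second.

*Step 5: the trace.* No point of $X$ is an eigenvector of $\pi$. So Lemma 6.2 returns $\operatorname{tr}\tau=t^2/q\in\mathbb F_\ell$, and multiplying by $q$ gives $t^2\bmod\ell$.

Every step other than the exponentiation in Step 2 costs $\Lambda(\ell^2)$. This proves Proposition 6.1, and with it Theorem A. ∎

## References

[AGS1] S. Abelard, P. Gaudry, P.-J. Spaenlehauer, *Improved complexity bounds for counting points on hyperelliptic curves*, Found. Comput. Math. 19 (2019); arXiv:1710.03448.

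[AGS2] S. Abelard, P. Gaudry, P.-J. Spaenlehauer, *Counting points on genus-3 hyperelliptic curves with explicit real multiplication*, ANTS XIII; arXiv:1806.05834.

[AH] L. Adleman, M.-D. Huang, *Counting points on curves and abelian varieties over finite fields*, J. Symbolic Comput. 32 (2001).

[BLS] A. Bostan, G. Lecerf, É. Schost, *Tellegen's principle into practice*, ISSAC 2003.

[BMSS] A. Bostan, F. Morain, B. Salvy, É. Schost, *Fast algorithms for computing isogenies between elliptic curves*, Math. Comp. 77 (2008).

[CCR] L. Charlap, R. Coley, D. Robbins, *Enumeration of rational points on elliptic curves over finite fields*, manuscript, 1991.

[CDS] E. Cattani, A. Dickenstein, B. Sturmfels, *Computing multidimensional residues*, Progr. Math. 143 (1996).

[GG] J. von zur Gathen, J. Gerhard, *Modern Computer Algebra*, 3rd ed., Cambridge University Press, 2013.

[GS1] P. Gaudry, É. Schost, *Modular equations for hyperelliptic curves*, Math. Comp. 74 (2005).

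[GS2] P. Gaudry, É. Schost, *Genus 2 point counting over prime fields*, J. Symbolic Comput. 47 (2012).

[GSh] J. von zur Gathen, V. Shoup, *Computing Frobenius maps and factoring polynomials*, Comput. Complexity 2 (1992).

[H] J. van der Hoeven, *On the complexity of multivariate polynomial division*, in Applications of Computer Algebra, Springer, 2017.

[HL1] J. van der Hoeven, G. Lecerf, *On the complexity exponent of polynomial system solving*, Found. Comput. Math. 21 (2021).

[HL2] J. van der Hoeven, G. Lecerf, *Fast computation of generic bivariate resultants*, J. Complexity 62 (2021).

[Ki] J. Kieffer, *Counting points on abelian surfaces over finite fields with Elkies's method*, arXiv:2203.02009.

[KS] E. Kaltofen, V. Shoup, *Fast polynomial factorization over high algebraic extensions of finite fields*, ISSAC 1997.

[KU] K. Kedlaya, C. Umans, *Fast polynomial factorization and modular composition*, SIAM J. Comput. 40 (2011), 1767–1802.

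[LLL] A. K. Lenstra, H. W. Lenstra, L. Lovász, *Factoring polynomials with rational coefficients*, Math. Ann. 261 (1982).

[LR] D. Lubicz, D. Robert, *Computing isogenies between abelian varieties*, arXiv:1001.2016 (January 2010 version).

[Mi] V. Miller, *The Weil pairing, and its efficient calculation*, J. Cryptology 17 (2004).

[Mu] D. Mumford, *On the equations defining abelian varieties I*, Invent. Math. 1 (1966).

[P1] J. Pila, *Frobenius maps of abelian varieties and finding roots of unity in finite fields*, Math. Comp. 55 (1990).

[P2] J. Pila, *Counting points on curves over families in polynomial time*, arXiv:math/0504570.

[PS] A. Poteaux, É. Schost, *Modular composition modulo triangular sets and applications*, Comput. Complexity 22 (2013).

[S1] R. Schoof, *Elliptic curves over finite fields and the computation of square roots mod p*, Math. Comp. 44 (1985).

[S2] R. Schoof, *Counting points on elliptic curves over finite fields*, J. Théor. Nombres Bordeaux 7 (1995).

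[Sh] V. Shoup, *Fast construction of irreducible polynomials over finite fields*, J. Symbolic Comput. 17 (1994).

[SS] I. Shparlinski, A. Sutherland, *On the distribution of Atkin and Elkies primes*, Found. Comput. Math. 14 (2014); arXiv:1112.3390.

[Ve] J. Vélu, *Isogénies entre courbes elliptiques*, C. R. Acad. Sci. Paris 273 (1971).

[Vi] G. Villard, *Elimination ideal and bivariate resultant over finite fields*, ISSAC 2023; arXiv:2302.08891.
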